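\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}

\title[Fibers over klt singularities]{Rational chain connectedness of fibers over klt singularities in positive characteristic}
\author{Claude}
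\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Shokurov's rational connectedness conjecture in positive characteristic for klt singularities that admit a log resolution: the fiber of a proper birational morphism over such a point is rationally chain connected. The dimension and the characteristic are arbitrary. The proof combines an extension theorem with a fixed ample twist and a substitute for the maximal rationally connected fibration, which we construct from purely inseparable covers. As an application, a rational map to a proper variety without rational curves is defined at every such point.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the following conjecture of Shokurov, which we state for klt pairs.

\begin{conj}[\cite{Sho00}]\label{conj}
Let $(X,\Delta)$ be a klt pair over an algebraically closed field, and let $g:Y\to X$ be a proper birational morphism. Then the fiber of $g$ over each closed point is rationally chain connected.
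\end{conj}

In characteristic zero, Hacon and McKernan deduced the conjecture from a theorem on Fano fibrations.

\begin{thm}[Special case of {\cite[Theorem~1.2]{HM07}}]\label{thm:HM}
Let $(X,\Delta)$ be a pair over $\mathbb C$, and let $f:X\to S$ be a projective morphism such that $-(K_X+\Delta)$ is $f$-ample. Let $g:Y\to X$ be a proper birational morphism. Then each connected component of each fiber of $f\circ g$ is rationally chain connected modulo the inverse image of the non-klt locus.
\end{thm}

In positive characteristic, results of this kind were obtained for threefolds in characteristic $p>5$ by Gongyo, Nakamura and Tanaka \cite{GNT19} and by Wang \cite{Wan15}, using the minimal model program. In arbitrary dimension, Jovinelly, Lehmann and Riedl recently proved that projective globally $F$-regular varieties are rationally chain connected \cite{JLR26a}. Their theorem does not apply to the components of the fiber of a resolution, which need not be rationally chain connected individually.

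Let $k$ be an algebraically closed field of characteristic $p>0$. Our main result is the following version of Theorem~\ref{thm:HM} over $k$.

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:main_intro}
Let $(X,\Delta)$ be a pair over $k$, and let $f:X\to S$ be a non-constant projective morphism to a variety such that $-(K_X+\Delta)$ is $f$-ample. Let $s\in S$ be a closed point such that $(X,\Delta,\mathfrak m_s\cO_X)$ has a log resolution. Let $g:Y\to X$ be a proper birational morphism. Then each connected component of $(f\circ g)^{-1}(s)$ is rationally chain connected modulo the inverse image of the non-klt locus of $(X,\Delta)$.
\end{thm}

Taking $f$ to be the identity, we obtain Conjecture~\ref{conj} at every point that has a log resolution.

\begin{cor}[Corollary~\ref{cor:main}]\label{cor:intro}
Let $(X,\Delta)$ be a klt pair over $k$, and let $x$ be a closed point such that $(X,\Delta,\mathfrak m_x)$ has a log resolution.
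\begin{enumerate}
\item The fiber over $x$ of every proper birational morphism $Y\to X$ is rationally chain connected.
\item Every rational map from $X$ to a proper variety without rational curves is defined at $x$.
\end{enumerate}
If the hypothesis holds at all closed points, then every proper birational morphism $Y\to X$ induces an isomorphism $\mathrm{CH}_0(Y)_{\bQ}\cong\mathrm{CH}_0(X)_{\bQ}$.
\end{cor}

Log resolutions are understood as in Definition~\ref{defn:res}. They exist locally in dimension at most three, but their existence is open in higher dimension, and we do not prove Conjecture~\ref{conj} without this hypothesis. Only the one log resolution in the statement is used. We need neither the minimal model program nor any assumption on the $F$-singularities of $X$.

The outline of the proof is that of \cite{HM07}. We treat the components $E$ of the fiber one at a time, after making each of them a log canonical place. Adjunction gives a divisor $\Theta$ on $E$ with $-(K_E+\Theta)$ ample, but $\Theta$ may have negative coefficients. For a $\bQ$-divisor $\Theta$, write
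\begin{equation}\label{eq:dec}
\Theta=\Sigma+B-R,\qquad N:=R-B,
\end{equation}
where $\Sigma$, $B$ and $-R$ are the parts of $\Theta$ with coefficients in $(0,1)$, $[1,\infty)$ and $(-\infty,0)$, respectively. We prove the following criterion.

\begin{thm}[Theorem~\ref{thm:criterion}]\label{thm:criterion_intro}
Assume that $k$ is uncountable. Let $E$ be a smooth projective variety, and let $\Theta$ be a $\bQ$-divisor with simple normal crossing support such that $-(K_E+\Theta)$ is ample. Suppose that $\vol(A+tN)$ is bounded on $t\ge0$ for each ample divisor $A$. Then either $E$ is rationally chain connected, or it is rationally chain connected modulo one irreducible component of $B$.
\end{thm}

The hypothesis on volumes is checked in Theorem~\ref{thm:extension} by lifting sections from $E$ with a fixed ample twist.

In characteristic zero, a criterion like Theorem~\ref{thm:criterion_intro} follows from the theorem of Graber, Harris and Starr and the additivity of the Kodaira dimension \cite[\S4]{HM07}. In characteristic $p$, the known form of the former requires separable rational connectedness, and the latter fails \cite{CEKZ21}. We replace them as follows. On every polarized normal variety we construct a rational fibration whose very general fibers are connected by rational curves, and such that push-forward by Frobenius in the direction of the base asymptotically does not lower slopes. Suppose that the base has positive dimension and that the generic fiber misses $B$. Then iterating the trace map produces subsheaves whose slopes grow too fast.

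Section~\ref{sec:defn} fixes the terminology and records a lemma on the trace map. The fibration is constructed in Section~\ref{sec:fib}. Section~\ref{sec:ext} contains the extension theorem, and Section~\ref{sec:crit} the proof of Theorem~\ref{thm:criterion_intro}. The main theorem and its corollary are deduced in Section~\ref{sec:main}.

\section{Definitions and conventions}\label{sec:defn}

The base field $k$ is algebraically closed of characteristic $p>0$. \textbf{Until Section~\ref{sec:main}, we assume that $k$ is uncountable.} The letter $q$ denotes a power $p^e$ of $p$. A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\bQ$-divisor such that $K_X+\Delta$ is $\bQ$-Cartier. We write snc for simple normal crossing.

We work with divisors rather than divisor classes, and regard $H^0(D)$ as a subspace of the function field. The product of two such subspaces is the span of the products of their elements.

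\begin{defn}
Let $F$ be a proper $k$-scheme. Two closed points are \emph{chain connected in $F$} if they are equal or lie on a connected finite union of rational curves in $F$. We call $F$ \emph{rationally chain connected} if this holds for any two closed points. Let $W\subset F$ be a closed subset. We call $F$ \emph{rationally chain connected modulo $W$} if either $F$ is rationally chain connected, or every closed point is chain connected to a point of $W$.
\end{defn}

If $F$ is projective, then chains of bounded degree form a proper family. Hence the points that are chain connected to $W$ form a countable union of closed subsets.

\begin{defn}\label{defn:res}
Let $(X,\Delta)$ be a pair and let $\mathfrak a\ne0$ be an ideal sheaf. A \emph{log resolution} of $(X,\Delta,\mathfrak a)$ is a projective birational morphism $g:Y\to X$ from a smooth variety with the following properties:
\begin{itemize}
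\item $\mathfrak a\cO_Y=\cO_Y(-F)$ for a divisor $F$;
\item there is an effective divisor $G$ such that $-G$ is $g$-ample;
\item the exceptional locus, the strict transform of $\Delta$, $F$ and $G$ are supported on one snc divisor.
\end{itemize}
\end{defn}

If $g$ is a composite of blow-ups along centers of codimension at least two, then one can take $G$ to be exceptional. For quasi-projective $X$ of dimension at most three, log resolutions exist by the resolution and principalization theorems of \cite{CP}.

Let $E$ be a smooth projective variety with function field $K$. Fix a non-zero rational top form $\omega$, and let $K_X$ be its divisor on any normal variety $X$ with function field $K$. Define $\Phi:K\to K$ so that the Cartier operator sends $u\omega$ to $\Phi(u)\omega$. Then $\Phi$ is additive, $\Phi^e(v^qu)=v\Phi^e(u)$, and
\begin{equation}\label{eq:trace}
\Phi^e\big(\cO_X(K_X+qD)\big)\subset\cO_X(K_X+D)
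\end{equation}
for every Weil divisor $D$ on $X$.

Let $\Lambda$ be an effective $\mathbb Z_{(p)}$-divisor on $E$. When $(q-1)\Lambda$ is integral and $T$ is a divisor, put
$$T_q:=qT-(q-1)(K_E+\Lambda).$$
Then $\Phi^e$ maps $\cO_E(T_q)$ to $\cO_E(T)$. This map is surjective at a closed point $x$ if and only if the local equation of $(q-1)\Lambda$ is not in $\mathfrak m_x^{[q]}$. We say that $(E,\Lambda)$ is \emph{$F$-pure} if it is surjective everywhere for all such $q$. This is the case if $\Lambda$ is reduced and snc, or if $\Lambda$ has multiplicity less than one at every point.

\begin{lem}\label{lem:trace}
Suppose that $(E,\Lambda)$ is $F$-pure. There is an ample divisor $T_0$ such that the following hold whenever $T-T_0$ and $T'-T_0$ are nef.
\begin{enumerate}
\item $\Phi^e(H^0(T_q))=H^0(T)$ for each $q$ such that $(q-1)\Lambda$ is integral.
\item If $\Lambda$ is reduced and snc, and $C$ is an effective divisor containing no stratum of $\Lambda$, then $\Phi^e(H^0(T_q-C))=H^0(T)$ for $q\gg0$.
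\item $H^0(T)H^0(T')=H^0(T+T')$.
\end{enumerate}
\end{lem}

We call such divisors $T$ \emph{sufficiently ample}, with respect to the finitely many $\Lambda$ under consideration. Part (1) is known: see \cite[Corollary~2.23]{Pat14}, and the proof of \cite[Theorem~3.4]{Eji22} for its use with a single ample twist that serves for all nef divisors.

\begin{proof}
We take $T_0$ such that $T_0-K_E-\Lambda$ is ample. Note that $(T_q)_{q'}=T_{qq'}$ and that $T_q-T_0$ is nef.

(1) Let $q_1=p^{e_1}>1$ be minimal such that $(q_1-1)\Lambda$ is integral. Apply Fujita's vanishing theorem \cite{Fuj83} to the kernel of the surjection
$$F^{e_1}_*\cO_E((1-q_1)(K_E+\Lambda))\to\cO_E.$$
For a suitable $T_0$, all the maps $H^0(T_{qq_1})\to H^0(T_q)$ are then surjective.

(2) At a closed point, let $x_1\cdots x_l$ and $c$ be equations of $\Lambda$ and $C$. Since $c\notin(x_1,\dots,x_l)$, we have $(x_1\cdots x_l)^{q-1}c\notin\mathfrak m^{[q]}$ for $q\gg0$. This condition is open and persists when $q$ increases. So there is a $q_2=p^{e_2}$ for which
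$$F^{e_2}_*\cO_E((1-q_2)(K_E+\Lambda)-C)\to\cO_E$$
is surjective. By Serre vanishing, $H^0(T_{qq_2}-C)\to H^0(T_q)$ is surjective for $q\gg0$. Now use (1).

(3) Apply Fujita's vanishing theorem to the ideal of the diagonal of $E\times E$.
\end{proof}

\section{Fibrations whose fibers have positive tangent sheaves}\label{sec:fib}

Throughout this section, $X$ is a normal projective variety of dimension $n\ge1$ with function field $K$, and $H$ is an ample $\bQ$-Cartier divisor. We put $\deg D:=D\cdot H^{n-1}$ for a Weil divisor $D$ on $X$.

Two subfields of $K^{1/p^\infty}$ are \emph{commensurable} if, for some $q$, each contains the $q$-th powers of the other. A \emph{form} is a field $M$ commensurable with $K$. It is the function field of the normal projective variety $X_M$ with the same underlying space as $X$ and with structure sheaf $M\cap\cO_X^{1/p^\infty}$. A \emph{sheaf on $M$} is a torsion-free coherent sheaf on $X_M$, and closed subsets of codimension at least two are ignored. We normalize degrees so that they are invariant under pullback to larger forms, and we identify a sheaf with these pullbacks. The isomorphism $M\to M^p$, $u\mapsto u^p$, carries a sheaf $\cV$ to a sheaf $\cV^{(p)}$ of degree $p\deg\cV$, whose pullback to $M$ is $F^*\cV$.

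On a sufficiently large form, the Harder--Narasimhan filtration of $\cV$ has strongly semistable factors (\cite[Theorem~2.7]{Lan04}, and \cite[\S3.1]{Lan22} for normal varieties). We call it the \emph{HN filtration}. The \emph{slopes} of $\cV$ are the slopes $\mu_1\le\mu_2\le\cdots$ of its factors, each repeated according to the rank. Let $\mu_-$ and $\mu_+$ denote the smallest and the largest slope, with $\mu_-(0)=+\infty$. The sum
$$s_i(\cV):=\mu_1+\dots+\mu_i$$
is the least degree of a quotient of rank $i$ of a pullback of $\cV$. Tensor products of strongly semistable sheaves are strongly semistable (\cite{RR84}, \cite[Theorem~6.1]{Lan04}, see also \cite{JLR26b}). Hence $\mu_-$ and $\mu_+$ are additive on tensor products.

For forms $M^p\subset M'\subset M$, let $\pi:X_M\to X_{M'}$ be the natural morphism, and let $\cT(M/M')$ be its relative tangent sheaf. We put $\cT_M:=\cT(M/M^p)$. In codimension one, $\cO_{X_M}$ has a $p$-basis over $\cO_{X_{M'}}$ \cite{KN82}. We use the following standard consequences (cf.\ \cite{Eke87}).

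\begin{itemize}
\item[(T1)] If $M^p\subset M''\subset M'\subset M$, then the sequence
$$0\to\cT(M/M')\to\cT(M/M'')\to\cT(M'/M'')\to0$$
is exact.
\item[(T2)] Let $\cH\subset\cT:=\cT(M/M')$ be a saturated subsheaf on $M$. If $2\mu_-(\cH)$ and $p\mu_-(\cH)$ both exceed $\mu_+(\cT/\cH)$, then $\cH$ is closed under brackets and $p$-th powers. Hence $\cH=\cT(M/M'')$ for an intermediate field $M''$.
\item[(T3)] Let $\cV$ be a sheaf on $M'$, and let $\cH\subset\pi^*\cV$ be saturated. The action of derivations on $\pi^*\cV$ gives a linear map $\cT(M/M')\to\mathcal Hom(\cH,\pi^*\cV/\cH)$. It vanishes if and only if $\cH$ descends to $M'$.
\item[(T4)] For a sheaf $\cV$ on $M$, we have
$$\mu_-(\pi_*\cV)\ge\mu_-(\cV)-np\max\{0,\mu_+(\cT(M/M'))\}.$$
If $\mu_-(\cT(M/M'))\ge d>0$, then the kernel of $\pi^*\pi_*\cV\to\cV$ has slopes at most $\mu_+(\cV)-d$.
\end{itemize}
For (T4), filter $\pi^*\pi_*\cV$ by the powers of the ideal of the diagonal. The $i$-th factor, $0\le i\le n(p-1)$, is the tensor product of $\cV$ with a truncated symmetric power of $\Omega_\pi$. This power is both a quotient and a subsheaf of $\Omega_\pi^{\otimes i}$ (cf.\ \cite{Sun08}).

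\begin{defn}
Let $M$ be a form, let $k\subset L\subset M$ be a subfield, and put $M_j:=LM^{p^j}$. We say that $L$ is \emph{positive} in $M$ if $M/L$ is separable, $\bigcap_jM_j=L$, and $\mu_-(\cT(M_j/M_{j+1}))>0$ for all $j\ge0$.
\end{defn}

For example, $K$ is positive in $K$. Fix a positive subfield $L\subset M$. For a field $L'$ commensurable with $L$, put $L'[j]:=L'M^{p^j}$. For $j\gg0$, separability gives $L'[j]=L'\otimes_{L^{p^j}}M^{p^j}$.

Let $L'^p\subset L''\subset L'$. For $j\gg0$, the generic fiber of $\cT(L'[j]/L''[j])$ is spanned by $\Der_{L''}(L')$. Restriction of derivations shows that these sheaves increase with $j$. They are also bounded. Indeed, a derivation is determined by its values on generators $z_i$ of $L'$, and a regular derivation sends $z_i$ to a function whose poles are at most twice those of $z_i$. So the sequence stabilizes. We put
$$\cT(L'/L''):=\cT(L'[j]/L''[j])\quad(j\gg0),\qquad\cN(L'):=\cT(L'/L'^p).$$
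These sheaves are pulled back from $L'[j]$ for every large $j$. They satisfy (T1), and $\cT(L'^p/L''^p)=\cT(L'/L'')^{(p)}$. We say that a saturated subsheaf of $\cN(L')$ is \emph{defined over} a field if the corresponding point of the Grassmannian of $\Der(L')$ is. Then (T2) holds for subsheaves defined over $L'$. If $L=K$, then $\cN(L')$ is simply $\cT_{L'}$.

\begin{lem}\label{lem:leafwise}
Put $\cG_j(L'):=\cT(L'[j]/L'[j+1])$. For $j\gg0$, there is an exact sequence
$$0\to\cG_j(L')\to\cT_{L'[j]}\to\cN(L')\to0,$$
and $\mu_-(\cG_j(L'))\to\infty$ as $j\to\infty$.
\end{lem}

\begin{proof}
Since $L'[j]^p=L'^p[j+1]$, (T1) gives the stated sequence, and also
$$0\to\cN(L')\to\cT_{L'[j+1]}\to\cG_j(L')^{(p)}\to0.$$
The map $\cG_{j+1}(L')\to\cG_j(L')^{(p)}$ is injective, because $L'$ and $L'[j]^p$ generate $L'[j+1]$. Both sides have the same rank and degree, so the map is an isomorphism. It remains to see that $\mu_-(\cG_j(L'))>0$ for $j\gg0$. Choose $q$ with $L'\subset L^{1/q}$. We have $L^{1/q}[j]=M_{j+e}^{1/q}$, so $\cG_j(L^{1/q})$ has positive slopes. Restriction of derivations embeds it in $\cG_j(L')$ as a subsheaf of full rank.
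\end{proof}

The second half of the next proof takes the kernel of a second fundamental form, as in \cite[\S3]{JLR26a}.

\begin{lem}\label{lem:descent}
Let $\cH$ be a non-zero proper term of the HN filtration of $\cN:=\cN(L')$, and put $\gamma:=\mu_-(\cH)-\mu_+(\cN/\cH)$. Suppose that $\cH$ is not defined over $L'$. Then there is a field $L'^p\subsetneq L''\subset L'$ such that the quotient $\cT(L''/L'^p)$ of $\cN$ has slopes at most $-p\gamma$.
\end{lem}

\begin{proof}
Choose $q$ such that $L'\subset L^{1/q}$ and $\cH$ is a sheaf on $M^{1/q}$. The sheaf $\cN$ is pulled back from each $M_j^{1/q}$. The slopes of $\cT(M_j^{1/q}/M_{j+1}^{1/q})$ are positive, while those of $\mathcal Hom(\cH,\cN/\cH)$ are at most $-\gamma$. By (T3), $\cH$ descends to every $M_j^{1/q}$. Thus it is defined over their intersection $L^{1/q}$.

Now let $q\ge p$ be minimal such that $\cH$ is defined over $L^\sharp:=L'^{1/q}$. The map
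$$\cN(L^\sharp)\to\mathcal Hom(\cH,\cN/\cH)$$
of (T3) is non-zero by minimality. Its kernel is spanned by the derivations of $L^\sharp$ that preserve the subspace defining $\cH$. These are closed under brackets and $p$-th powers, so the kernel is $\cT(L^\sharp/L^\flat)$ for a field $L^\flat\supsetneq(L^\sharp)^p$. By (T1), the slopes of $\cT(L^\flat/(L^\sharp)^p)$ are at most $-\gamma$. Take $L'':=(L^\flat)^q$.
\end{proof}

\begin{lem}\label{lem:shrink}
Let $L_0$ be commensurable with $L$, and let $\eta>0$. There are fields $L_0\subset L_1\subset\dots\subset L_c$ with $L_{l+1}^p\subset L_l$ such that
\begin{enumerate}
\item each $\cT(L_{l+1}/L_l)$ has negative slopes,
\item $\mu_-(\cN(L_c))\ge-\eta$, and
\item if $s_i(\cN(L_0))>0$, then $s_i(\cN(L_c))\ge s_i(\cN(L_0))$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\cN:=\cN(L_0)$, and suppose that $a:=-\mu_-(\cN)>\eta$. The $n$ intervals $(-2pt,-t]$ with $t=a/(2p)^l$, $1\le l\le n$, are disjoint and do not contain $-a$. Hence one of them contains no slope of $\cN$. Fix the corresponding $t$, and let $\cH$ be the part of the HN filtration with slopes greater than $-t$. It may be zero. The quotient $\cN/\cH$ is non-zero and has slopes at most $-2pt$.

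There is a field $L_0^p\subsetneq L''\subset L_0$ such that $\mathcal Q:=\cT(L''/L_0^p)$ has slopes at most $-2pt$. If $\cH$ is defined over $L_0$, this follows from (T2). Otherwise it follows from Lemma~\ref{lem:descent}, since $\gamma\ge(2p-1)t$.

Put $L_1:=L''^{1/p}$. Then $\cT(L_1/L_0)^{(p)}=\mathcal Q$, which gives (1). We have exact sequences
\begin{gather*}
0\to\cT(L_0/L'')\to\cN\to\mathcal Q\to0,\\
0\to\cT(L_1/L_0)\to\cN(L_1)\to\cT(L_0/L'')\to0.
\end{gather*}
Therefore
\begin{equation}\label{eq:gain}
\deg\cN(L_1)-\deg\cN=-(1-p^{-1})\deg\mathcal Q\ge t>\eta/(2p)^n.
\end{equation}
Let $\sigma_l(\cV)$ be the largest degree of a subsheaf of rank at most $l$ of a pullback of $\cV$. The two sequences and (1) give $\sigma_l(\cN(L_1))\le\sigma_l(\cN)$. Let $m$ be the rank of $\cN$. We always have $s_i\ge\deg-\sigma_{m-i}$, with equality if $s_i>0$. This proves (3) for one step.

We repeat the construction as long as (2) fails. The degrees are bounded above by $\sigma_m(\cN)$, so the process stops by \eqref{eq:gain}.
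\end{proof}

We now construct the fibration. Step~2 below adapts the algebraicity argument for positive foliations of Bost, Bogomolov--McQuillan and Campana--P\u aun \cite{Bos01,BM16,CP19}.

\begin{prop}\label{prop:existence}
There is a form $M\subset K$ with a positive subfield $L$ such that $\deg\cN(L')\le0$ for every field $L'$ commensurable with $L$.
\end{prop}

\begin{proof}
Let $b\in\{0,\dots,n\}$ be maximal such that $s_b(\cT_M)\le0$ for all forms $M$. If $b=n$, take $L=M=K$. Suppose that $r:=n-b>0$. Some form has $s_{b+1}=d>0$. Put $\varepsilon:=d/10$. By Lemma~\ref{lem:shrink} for $L=K$, there is a form $M=M_0$ with $s_{b+1}(\cT_M)\ge d$ and $\mu_-(\cT_M)\ge-\varepsilon/n$.

\emph{Step 1.} Put $d_0:=d$ and $d_{i+1}:=pd_i-\varepsilon$. This sequence increases, and $d_i\ge p^id/2$. We construct forms $M_0\supset M_1\supset\cdots$ such that $\cT_i:=\cT_{M_i}$ satisfies
$$\mu_-(\cT_i)\ge-\varepsilon/n,\qquad s_{b+1}(\cT_i)\ge d_i.$$
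Suppose that $M_i$ is given. Since $s_b(\cT_i)\le0$, the lowest $b$ slopes of $\cT_i$ lie in $[-\varepsilon/n,\varepsilon]$, and the others are at least $d_i$. Let $\cG_i$ be the term of rank $r$ of the HN filtration. It is defined over $M_i$ by Lemma~\ref{lem:descent}, because $-p(d-\varepsilon)<\mu_-(\cT_i)$. By (T2), $\cG_i=\cT(M_i/M_{i+1})$ for a form $M_{i+1}$. By (T1), we have an exact sequence
$$0\to\cT_i/\cG_i\to\cT_{i+1}\to\cG_i^{(p)}\to0,$$
whose first term is $\cT(M_{i+1}/M_i^p)$. Hence $\mu_-(\cT_{i+1})\ge-\varepsilon/n$.

Consider a quotient of $\cT_{i+1}$ in which the image of $\cT_i/\cG_i$ does not have full rank. This image has degree at least $-\varepsilon$, and its cokernel is a quotient of $\cG_i^{(p)}$ of positive rank. So the quotient has degree at least $d_{i+1}$. In particular, $s_{b+1}(\cT_{i+1})\ge d_{i+1}$, and the construction continues.

The quotient $\cT_{i+1}/\cG_{i+1}$ has degree at most zero, so $\cT_i/\cG_i$ maps onto it generically. Both have rank $b$. Therefore $\cG_{i+1}\cap\cT(M_{i+1}/M_i^p)=0$, which means that $M_{i+2}M_i^p=M_{i+1}$. By induction,
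\begin{equation}\label{eq:compositum}
M_{i+1}M^p=M_1\qquad\text{for all }i\ge0.
\end{equation}

\emph{Step 2.} Put $L:=\bigcap_iM_i$. Finitely many elements of $M$ that are linearly independent over $L$ are independent over $M_i$ for $i\gg0$. Indeed, their rank over $M_i$ is eventually constant. A maximal independent subset at that stage is then maximal for all larger $i$, and the coefficients expressing the other elements lie in every $M_i$.

By \eqref{eq:compositum} and the equality $[M_1:M_{i+1}]=[M^p:M_i^p]$, the fields $M^p$ and $M_{i+1}$ are linearly disjoint over $M_i^p$. Hence the $p$-th powers of $L$-independent elements are $L$-independent. Thus $M/L$ is separable. Its transcendence degree $r'$ is at least $r$, since $LM^p\subset M_1$.

We show that $r'\le r$. Choose a transcendence basis of $M/L$, and let $D>0$ be a divisor on $X_M$ bounding its poles. Let $\pi_i:X_M\to X_{M_i}$ be the natural morphism. Let $\cW_i\subset\pi_{i*}\cO(mD)$ be the subsheaf generated by the monomials of degree at most $m$ in this basis, and let $w_i$ be its rank. Then $\deg\cW_i\ge0$, and $w_i=\binom{m+r'}{r'}$ for $i\gg0$. By (T4), $\pi_{i*}\cO(mD)$ has slopes at most $m\deg D$, and the kernel of the surjection $\cW_{i+1}\to\cW_i$ has slopes at most $m\deg D-d_i$. Let $l$ be minimal with $d_l\ge2m\deg D$, so that $p^l=O(m)$. For $i\ge l$, we get
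$$0\le\deg\cW_i\le w_l\,m\deg D-(w_i-w_l)\,m\deg D.$$
Hence $w_i\le2w_l\le2p^{rl}=O(m^r)$, and so $r'=r$. Comparing degrees of field extensions gives $M_i=LM^{p^i}$. Thus $L$ is positive in $M$.

\emph{Step 3.} For $L'$ commensurable with $L$, the sheaf $\cN(L')$ has rank $b$. By Lemma~\ref{lem:leafwise}, $\deg\cN(L')=s_b(\cT_{L'[j]})\le0$ for $j\gg0$. Finally, replace $L$ and $M$ by $L^q$ and $M^q$ to arrange that $M\subset K$.
\end{proof}

For the rest of the section, $L\subset M\subset K$ are as in Proposition~\ref{prop:existence}.

\begin{prop}\label{prop:noloss}
For each $\eta>0$, there is a $q_0$ with the following property. Let $q\ge q_0$, let $j$ be large in terms of $q$, and let $\rho:X_{L[j]}\to X_{L^q[j]}$ be the natural morphism. Then every sheaf $\cV$ on $L[j]$ satisfies
$$\mu_-(\rho_*\cV)\ge\mu_-(\cV)-\eta q.$$
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:shrink} to $L_0=L$ and $\eta':=\eta/(2n^2p)$. Since $\deg\cN(L_c)\le0$, we have $\mu_+(\cN(L_c))\le n\eta'$. For $q\ge p^c$, factor $\rho$ by means of the three chains
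\begin{gather*}
L\supset L_1^p\supset L_2^{p^2}\supset\dots\supset L_c^{p^c},\\
L_c^{p^c}\supset L_c^{p^{c+1}}\supset\dots\supset L_c^q,\\
L_c^q\supset L_{c-1}^q\supset\dots\supset L^q.
\end{gather*}
Every step has height one, so (T4) applies. Along the first chain, $\mu_-$ drops by at most a constant independent of $q$ and $j$. Along the second, it drops by at most $np\sum_{i<e}p^in\eta'\le\eta q/2$. Along the third it does not drop, by Lemma~\ref{lem:shrink}~(1).
\end{proof}

Let $X\to E$ be a birational morphism to a projective variety, and let $Z$ be a projective variety with function field $L$. The closure of the graph of $E\dashrightarrow Z$ projects to $Z$. We call the fibers of this projection the \emph{leaves} in $E$. An element of $K$ that is separably algebraic over $L$ lies in every $M_j$, hence in $L$. So the general leaf is irreducible.

\begin{prop}\label{prop:leaves}
Any two points of a very general leaf are chain connected in $E$.
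\end{prop}

\begin{proof}
We may assume that the leaves have positive dimension. A separating transcendence basis of $L/k$ defines a generically smooth rational map $h:X_{M_j}\dashrightarrow\bP^b$. For $j\gg0$, Lemma~\ref{lem:leafwise} shows that the dual of $\Omega_h$ is $\cG_j(L)$, and that the torsion of $\Omega_h$ has degree $\deg h^*\cT_{\bP^b}-\deg\cN(L)$. This degree is independent of $j$. Fix $j$ such that it is less than $\mu_-(\cG_j(L))$.

Let $X'$ be the closure of the graph of $h$. Take a smooth projective alteration $\widetilde X\to X'$ \cite{dJ96}, and let $\cW$ be the pullback of $\Omega_{X'/\bP^b}$. With respect to the pullback of $H$, strong semistability is preserved and divisors contracted in $X_{M_j}$ have degree zero. Hence $\mu_-(\cW^\vee)$ exceeds the degree of the torsion of $\cW$. This remains true for the ample class $H+\varepsilon A$, where $A$ is ample on $\widetilde X$ and $\varepsilon$ is small. Indeed, $\mu_-$ is superadditive in the curve class and is finite for each $H^iA^{n-1-i}$.

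We use Langer's restriction theorem \cite[Theorem~3.1 and Corollary~3.11]{Lan04}. For a strongly semistable sheaf of slope $\mu$ on a smooth polarized variety, it shows that the restriction to a very general hypersurface of degree $a$ has all its slopes equal to $a\mu+O(\sqrt a)$. Apply this to the HN factors of $\cW^\vee$, and repeat on the hypersurface. We find that a very general complete intersection curve $C\subset\widetilde X$ of suitable degrees satisfies
$$\mu_-\big((\cW|_C)^\vee\big)>\delta:=\text{the length of the torsion of }\cW|_C.$$

The morphism $V:=C\times_{\bP^b}X'\to C$ has a tautological section, along which $\Omega_{V/C}$ restricts to $\cW|_C$. It is smooth at the generic point of this section. We apply N\'eron's smoothening \cite[\S3.3, Lemma~1 and Proposition~5]{BLR90}. Blowing up a point of the section at which the morphism is not smooth lowers the length of the torsion by at least one. It also twists the dual of the conormal sheaf by the ideal of that point. After at most $\delta$ such blow-ups, we obtain $V'\to C$ that is smooth along the section, with normal bundle of positive slopes. After a Frobenius base change $C'\to C$, the normal bundle $\mathcal E$ satisfies $H^1(C',\mathcal E(-c_1-c_2))=0$ for all $c_1,c_2\in C'$.

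For some $q$, the variety $X_{M_j}$ maps to the Frobenius twist $E^{(q)}$. We identify $E^{(q)}$ with $E$ as a topological space, which preserves rational curves. Let $W\subset C'\times E$ be the closure of the image of an irreducible neighborhood of the section. By the vanishing of $H^1$, the section deforms in an irreducible family $\mathcal M$ for which the evaluation map $\mathcal M\times C'\times C'\to W\times W$ is dominant.

Let $(c,x)$ and $(c,x')$ be points of $W$ over the same point $c$. By dominance, there are a rational map $C'\times\Spec k[[t]]\dashrightarrow E$ and two sections through $(c,0)$ whose images specialize to $x$ and $x'$. Resolve this map by blowing up points. The image of the fiber over $(c,0)$ connects $x$ and $x'$.

For general $c$, the fiber $W_c$ contains the leaf through the image of $c$. The curves $C$ pass through the very general point of $\widetilde X$, so the proposition follows.
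\end{proof}

\section{Extension of sections with a fixed ample twist}\label{sec:ext}

The theorem of this section replaces the use of the extension theorem in \cite[Theorem~5.1~(4)]{HM07}. Its proof follows the inductive scheme of Siu and P\u aun \cite{Siu98,Pau07}, with Lemma~\ref{lem:trace} in place of $L^2$ extension.

\begin{thm}\label{thm:extension}
Let $g:Y\to X$ be a birational morphism of normal varieties that are projective over an affine variety, with $Y$ smooth. Let $\Gamma$ be a $\bQ$-divisor on $Y$ with snc support. Suppose that
\begin{itemize}
\item $-(K_Y+\Gamma)$ is ample,
\item the components of $\Gamma$ with negative coefficients are $g$-exceptional, and
\item $E$ is a component of $\Gamma$ with coefficient one that is projective over $k$.
\end{itemize}
Put $\Theta:=(\Gamma-E)|_E$, and define $N$ by \eqref{eq:dec}. Then $\vol(A+tN)$ is bounded on $t\ge0$ for each ample divisor $A$ on $E$.
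\end{thm}

\begin{proof}
Define $K_Y$ by a top form with a simple pole along $E$, and let $\omega$ be its residue. Then $K_E=(K_Y+E)|_E$. Write $\Gamma-E=\Sigma_Y+B_Y-R_Y$ and $N_Y=R_Y-B_Y$ as in \eqref{eq:dec}, and put $\Xi:=-(K_Y+\Gamma)$. We have
$$N_Y=K_Y+E+\Sigma_Y+\Xi,\qquad N_Y|_E=N.$$
We only use divisors $D$ on $Y$ whose support does not contain $E$, and we write $H^0(D)$ for $H^0(E,D|_E)$. Let $V(D)\subset k(E)$ be the image of $H^0(Y\setminus\Supp R_Y,D)$ under restriction. These spaces have the following properties.
\begin{itemize}
\item[(i)] $V(D)V(D')\subset V(D+D')$, and $V(D+aN_Y)\subset V(D)$ for $a\ge0$ with $aN_Y$ integral.
\item[(ii)] $H^0(D)\subset V(D)$ if $H^1(Y,D-E)=0$.
\item[(iii)] $\Phi^e(V(K_Y+E+qD))\subset V(K_Y+E+D)$.
\end{itemize}
The last one holds because the Cartier operator commutes with the residue along $E$.

\emph{Step 1.} Let $\Lambda\le\lceil\Sigma_Y\rceil$ be a reduced divisor, and put $J:=K_Y+E+\Lambda$. Let $T$ be an ample divisor on $Y$. Let $Q$ be a divisor on $Y$ such that $Q|_E$ and $(Q+J)|_E$ are sufficiently ample. Let $\sigma\in H^0(T-Q+C)$, where $C\ge0$ is supported on $R_Y$. We claim that
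\begin{equation}\label{eq:step}
\sigma H^0(Q)\subset V(T)\quad\Longrightarrow\quad\sigma H^0(Q+J)\subset V(T+J).
\end{equation}
Choose $c$ such that $(cT+J)|_E$ is sufficiently ample and $H^0(cT+J)\subset V(cT+J)$. For $q>c$, Lemma~\ref{lem:trace}~(3) gives
\begin{align*}
\sigma^qH^0(qQ+J-cC)&\subset\sigma^{q-c}H^0((q-c)Q+cT+J)\\
&=\big(\sigma H^0(Q)\big)^{q-c}H^0(cT+J)\\
&\subset V(qT+J)\subset V(K_Y+E+q(T+\Lambda)).
\end{align*}
The divisor $C|_E$ contains no stratum of $\Lambda|_E$, since $\Gamma$ has snc support. By Lemma~\ref{lem:trace}~(2), $\Phi^e$ maps the left-hand side onto $\sigma H^0(Q+J)$ for $q\gg0$. Now \eqref{eq:step} follows from (iii).

\emph{Step 2.} We may assume that $A$ is the restriction of an ample divisor on $Y$, again denoted by $A$, and that $t>0$ is rational. Let $m$ be sufficiently large and divisible, and put $r:=mt$. Then $r\Gamma$ is integral, $(mA+r\Xi)|_E$ is sufficiently ample, and $H^0(mA+r\Xi)\subset V(mA+r\Xi)$.

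Write $r\Sigma_Y=\Lambda_1+\dots+\Lambda_r$ with reduced divisors $\Lambda_i$, possibly zero. Choose $Q_0$ such that $H^0(Q_0)\subset V(Q_0)$ and such that
$$Q_i:=Q_0+i(K_Y+E)+\Lambda_1+\dots+\Lambda_i\qquad(0\le i\le r)$$
are ample on $Y$ and sufficiently ample on $E$. Put $W:=H^0(mA+rN_Y)$. We prove by induction on $l\ge0$ that
\begin{equation}\label{eq:tower}
W^lH^0(Q_0)\subset V(lmA+Q_0).
\end{equation}
Let $\sigma\in W^l\subset H^0(lmA+lrR_Y)$. Applying \eqref{eq:step} $r$ times, with $T=lmA+Q_i$ and $Q=Q_i$, we get $\sigma H^0(Q_r)\subset V(lmA+Q_r)$. Note that $Q_r+r\Xi=Q_0+rN_Y$. Multiplying by $H^0(mA+r\Xi)$ and using (i), we obtain
$$\sigma WH^0(Q_0)\subset\sigma H^0(Q_0+mA+rN_Y)\subset V((l+1)mA+Q_0).$$
This proves \eqref{eq:tower}.

\emph{Step 3.} Choose an effective Cartier divisor $A_X$ on $X$ with $g^*A_X\ge A$. Let $A'$ be $g^*A_X$ with the component $E$ removed. Define $Q'$ from $Q_0$ in the same way. Since $R_Y$ is $g$-exceptional, a section of $lmA+Q_0$ over $Y\setminus\Supp R_Y$ is a global section of the corresponding Cartier divisor on $X$. It is also regular along $E$. Hence
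$$V(lmA+Q_0)\subset H^0(lmA'+Q').$$
By \eqref{eq:tower}, $\dim W^l\le h^0(E,lmA'+Q')$ for all $l$.

Suppose that $A+tN$ is big, and put $n:=\dim E$. By Fujita's approximation theorem \cite{Tak07}, $\vol(A+tN)$ is the supremum of $P^n$, where $P$ runs over the ample $\bQ$-divisors on birational models of $E$ such that the pullback of $A+tN$ is the sum of $P$ and an effective divisor. Given $P$, take $m$ sufficiently divisible. Then $W$ contains $H^0(mP)$, and $\dim W^l\ge h^0(lmP)$. Letting $l\to\infty$ gives $P^n\le\vol(A'|_E)$. This bound does not depend on $t$.
\end{proof}

\section{Fano pairs with non-effective boundaries}\label{sec:crit}

The goal of this section is the following criterion.

\begin{thm}\label{thm:criterion}
Let $E$ be a smooth projective variety of dimension $n$, and let $\Theta$ be a $\bQ$-divisor with snc support such that $-(K_E+\Theta)$ is ample. Define $\Sigma$, $B$, $R$ and $N$ by \eqref{eq:dec}. Suppose that $\vol(A+tN)$ is bounded on $t\ge0$ for each ample divisor $A$. Then either $E$ is rationally chain connected, or it is rationally chain connected modulo one irreducible component of $B$.
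\end{thm}

We may assume that $n\ge1$, and we fix a very ample divisor $A$ on $E$. We first turn the hypothesis on volumes into a polarization. This requires a Fujita approximation whose relative canonical divisor has small degree. In characteristic zero, such approximations were conjectured by Li \cite{Li21} and constructed by means of multiplier ideals; see \cite{Tru26}. We use test ideals instead.

\begin{lem}\label{lem:polarization}
For each $\varepsilon>0$, there are a birational morphism $\phi:X\to E$ from a normal projective variety and an ample $\bQ$-Cartier divisor $H$ on $X$ such that $H-\phi^*A$ is $\bQ$-linearly equivalent to an effective divisor and
$$(\phi^*N+K_{X/E})\cdot H^{n-1}<\varepsilon.$$
\end{lem}

\begin{proof}
We omit pullbacks from the notation.

\emph{Step 1.} We recall the differentiability of the volume \cite{BFJ09,Cut15}. Let $D$ be a big $\bQ$-divisor. A sequence of nef $\bQ$-divisors $H_i$ on birational models of $E$ \emph{approximates} $D$ if $H_i^n\to\vol(D)$ and $H_i\le D_i$ for $\bQ$-divisors $D_i$ on $E$ converging numerically to $D$. For such a sequence and each $\bQ$-divisor $G$,
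\begin{equation}\label{eq:diff}
\partial_G\vol(D):=\frac{d}{dt}\Big|_{t=0}\vol(D+tG)=n\lim_iG\cdot H_i^{n-1}.
\end{equation}
Indeed, write $G$ as a difference of ample divisors, and use Siu's inequality $\vol(P-Q)\ge P^n-nP^{n-1}Q$ for nef $P$ and $Q$. This gives
$$\vol(D_i+tG)\ge H_i^n+nt\,G\cdot H_i^{n-1}-Ct^2$$
for $|t|\le1$, with $C$ independent of $i$. Pass to the limit along any subsequence on which $G\cdot H_i^{n-1}$ converges. Since $\vol^{1/n}$ is concave on the big cone, \eqref{eq:diff} follows.

\emph{Step 2.} There is a $\bQ$-divisor $D$ such that $D-A$ is big and $\partial_N\vol(D)<n\varepsilon/2$. To see this, put $v(t):=\vol(2A+tN)$. If $v(t)>0$ and $v'(t)\le0$ for some rational $t\ge0$, take a large multiple of $2A+tN$. Otherwise $v$ is positive and non-decreasing on $t\ge0$, so $N$ is pseudo-effective. As $v$ is bounded, we can take $D=2A+tN$ for a suitable rational $t$.

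\emph{Step 3.} Put $G_0:=K_E+(n+1)A$, which is globally generated. For $m$ with $mD$ integral, let $\mathfrak b_m:=\tau(\|mD\|)$ be the asymptotic test ideal. We use two facts from \cite{Mus13}: the sheaf $\mathfrak b_m\otimes\cO_E(mD+G_0)$ is globally generated, and $\mathfrak b_m^l$ contains the base ideal of $|lmD|$ for all $l$. Let $X\to E$ be the normalized blow-up of $\mathfrak b_m$, and write $\mathfrak b_m\cO_X=\cO_X(-F)$. The divisors
$$Q:=mD+G_0+A-F,\qquad P:=G_0+(n+1)Q$$
on $X$ are ample and globally generated.

For $q\gg0$, the sheaf $F^e_*\cO_X(K_X+q(n+1)Q)$ is $0$-regular with respect to $Q$, hence globally generated. The trace map is surjective on the smooth locus, so $|K_X+(n+1)Q|$ has no fixed component. The same is then true of $|P+K_{X/E}|$, since
$$P+K_{X/E}=K_X+(n+1)(Q+A).$$
Let $P'$ be the moving part of this system on a model over $X$ that resolves it. As $K_{X/E}\ge0$, the divisor $P'-P$ is effective, and its push-forward to $X$ is $K_{X/E}$. Hence
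$$P'^n\ge P'\cdot P^{n-1}=P^n+K_{X/E}\cdot P^{n-1}.$$
Put $G_1:=G_0+A+G_0/(n+1)$ and
$$H_m:=\frac{P}{(n+1)m}=D+\frac{G_1}{m}-\frac Fm.$$
Sections of $P+K_{X/E}$ are sections of $(n+1)(mD+G_1)$ on $E$. Therefore
\begin{equation}\label{eq:upper}
H_m^n+\frac{K_{X/E}\cdot H_m^{n-1}}{(n+1)m}\le\vol\Big(D+\frac{G_1}m\Big).
\end{equation}

Let $P_l$ be the moving part of $|l!\,D|$ divided by $l!$. By Fujita's approximation theorem, the sequence $P_l$ approximates $D$. The second fact on $\mathfrak b_m$ gives $H_m\ge P_l+G_1/m$ for $l\gg0$. Both sides are nef, so \eqref{eq:diff} yields
\begin{equation}\label{eq:lower}
H_m^n\ge\vol(D)+\frac1m\,\partial_{G_1}\vol(D).
\end{equation}
By \eqref{eq:upper} and \eqref{eq:lower}, we have $K_{X/E}\cdot H_m^{n-1}\to0$, and the sequence $H_m$ approximates $D$. So $\lim_mN\cdot H_m^{n-1}<\varepsilon/2$ by Step~2. Finally, since $D-A$ is big, $P_l-A$ is $\bQ$-linearly equivalent to an effective divisor for $l\gg0$. Hence so is $H_m-A$. Take $H:=H_m$ with $m\gg0$.
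\end{proof}

Given $(X,H)$, choose $L\subset M\subset K$ by Proposition~\ref{prop:existence}, and let $\pi_j:X\to X_{M_j}$ be the natural morphism. Let $D$ be a Weil divisor on $X$ and let $\lambda\in\mathbb R$. We define $\cS(D,\lambda)$ to be the set of $u\in K$ with the following property: for every $j\gg0$, the element $u$ lies in the generic fiber of a subsheaf $\cV\subset\pi_{j*}\cO_X(D)$ on $M_j$ with $\mu_-(\cV)\ge\lambda$.

\begin{lem}\label{lem:S}
The set $\cS(D,\lambda)$ is an $L$-subspace of $K$ that increases with $D$. Moreover:
\begin{enumerate}
\item $H^0(X,D)\subset\cS(D,0)$, and $\cS(D,\lambda)\cS(D',\lambda')\subset\cS(D+D',\lambda+\lambda')$.
\item If $\cS(D,\lambda)\ne0$, then $\lambda\le\deg D$.
\item If $P$ is the polar divisor on $X$ of an element of $L$, then $\cS(D,\lambda)\subset\cS(D+aP,\lambda+a\deg P)$ for every integer $a$.
\item For each $\eta>0$, there is a $q_0$ such that for all $q\ge q_0$, $D$ and $\lambda$,
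$$\Phi^e\big(\cS(K_X+qD,q\lambda)\big)\subset\cS(K_X+D,\lambda-\eta).$$
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion and (1) follow by taking sums of subsheaves and images of tensor products. For (2), a non-zero subsheaf $\cV$ gives a non-zero map $\pi_j^*\cV\to\cO_X(D)$. For (3), note that $P=\pi_j^*P_j$ for a divisor $P_j$, because $L\subset M_j$. The subsheaf $\cO(aP_j)$ of $\pi_{j*}\cO_X(aP)$ shows that $1\in\cS(aP,a\deg P)$, and we apply (1).

For (4), take $q_0$ from Proposition~\ref{prop:noloss}. Let $u$ lie in the generic fiber of a subsheaf $\cV\subset\pi_{(j+e)*}\cO_X(K_X+qD)$ with $\mu_-(\cV)\ge q\lambda$, where $j\gg0$. We have $L^q[j+e]=M_j^q$. The push-forward $\rho_*\cV$ to this form has slopes at least $q(\lambda-\eta)$. Transport it to $M_j$ by the $q$-th power isomorphism $M_j\cong M_j^q$. We get a sheaf $\cV'$ on $M_j$ with slopes at least $\lambda-\eta$. By \eqref{eq:trace}, $\Phi^e$ defines a linear map $\cV'\to\pi_{j*}\cO_X(K_X+D)$. The generic fiber of its image contains $\Phi^e(u)$.
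\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Put $\Xi:=-(K_E+\Theta)$, so that $N=K_E+\Sigma+\Xi$. Choose $r$ such that $r\Theta$ is integral and $r\Xi-A$ is ample. Since the coefficients of $\Sigma$ are less than one, we can write
$$r\Sigma=\Lambda_1+\dots+\Lambda_{r-1}$$
with reduced snc divisors $\Lambda_i$, possibly zero. The pseudo-effective classes of $A$-degree one form a compact set. So there is an integer $c\ge1$ such that $c\,(P\cdot A^{n-1})A-P$ is nef for every effective divisor $P$ on $E$.

Choose $\phi:X\to E$ and $H$ by Lemma~\ref{lem:polarization} so that
\begin{equation}\label{eq:small}
r\deg(\phi^*N+K_{X/E})<\frac1{3c}.
\end{equation}
Choose $L$ as above. If $L=k$, then $E$ is a leaf, and it is rationally chain connected by Proposition~\ref{prop:leaves}. If the generic leaf meets a component $B_0$ of $B$, then every leaf does. A very general point of $E$ is then chain connected to $B_0$ by Proposition~\ref{prop:leaves}, and hence so is every point.

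We assume that $L\ne k$ and that the generic leaf $G\subset E\times_k\Spec L$ is disjoint from $B$, and derive a contradiction.

\emph{Step 1: choice of divisors.} Take $z\in L\setminus k$. Let $P_E$ and $P$ be its polar divisors on $E$ and on $X$, and put $d:=P_E\cdot A^{n-1}\ge1$. Then $P\le\phi^*P_E$ and $\phi_*P=P_E$. The divisor $P$ moves in a pencil without fixed components, and $H-\phi^*A$ is $\bQ$-linearly equivalent to an effective divisor. Hence
$$\deg P\ge P\cdot(\phi^*A)^{n-1}=d.$$
Choose $\nu\in\{cd+1,cd+2\}$ prime to $p$, and put $\Lambda_r:=P_E/\nu$. The multiplicities of $P_E$ are at most $d$, so $(E,\Lambda_r)$ is $F$-pure. By the choice of $c$, the divisor $r\Xi-\Lambda_r$ is ample. Put
\begin{align*}
S_i&:=\Lambda_i,&\gamma_i&:=0\quad(1\le i<r),\\
S_r&:=r\Xi,&\gamma_r&:=\frac{\deg P}{\nu}\ge\frac1{3c}.
\end{align*}
For a divisor $Q_0$ on $E$, define $Q_i:=Q_{i-1}+K_E+S_i$. Then $Q_r=Q_0+rN$. We choose $Q_0$ such that all $Q_i$ are sufficiently ample and $H^0(E,Q_r)\otimes L\to H^0(G,Q_r|_G)$ is surjective. The scheme $G$ is integral with function field $K$, and $N|_G=R|_G$ is effective. Therefore
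\begin{equation}\label{eq:span}
H^0(E,Q_0)\subset L\cdot H^0(E,Q_r).
\end{equation}

\emph{Step 2: the slopes.} For $l\ge0$ and $0\le i\le r$, put
$$D_{l,i}:=\phi^*(Q_i+lrN)+(lr+i)K_{X/E}.$$
Then $D_{l,i}=D_{l,i-1}+K_X+\phi^*S_i$ and $D_{l,r}=D_{l+1,0}$. Define
$$\lambda_{l,i}:=\sup\{\lambda\mid H^0(E,Q_i)\subset\cS(D_{l,i},\lambda)\}.$$
By Lemma~\ref{lem:S} and \eqref{eq:span},
\begin{equation}\label{eq:lambda}
\lambda_{0,0}\ge0,\qquad\lambda_{l+1,0}\ge\lambda_{l,r},\qquad\lambda_{l,i}\le\deg D_{l,i}.
\end{equation}

We check that $\lambda_{l,i}>-\infty$. The valuation of a component of $\phi^*B$ is non-trivial on $L$. Otherwise it would have a center on the proper $L$-scheme $G$, and this center would lie over $B$. By weak approximation, some element of $L$ has a pole along every component of $\phi^*B$. Since
$$H^0(E,Q_i)\subset H^0(X,D_{l,i}+lr\phi^*B),$$
the claim follows from Lemma~\ref{lem:S}~(1) and (3), with $a$ negative.

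\emph{Step 3: the trace map.} We claim that
\begin{equation}\label{eq:increase}
\lambda_{l,i}\ge\lambda_{l,i-1}+\gamma_i.
\end{equation}
Take real numbers $\lambda<\lambda_{l,i-1}$ and $\lambda'<\lambda_{l,i}$, and let $\eta>0$. Let $q$ be large with $\nu\mid q-1$. We have
$$H^0\big(E,(q-1)(S_i-\Lambda_i)\big)\subset\cS\big((q-1)\phi^*S_i,(q-1)\gamma_i\big).$$
For $i<r$, this holds because the left-hand side is $k$ and $S_i\ge0$. For $i=r$, it follows from $P\le\phi^*P_E$ and Lemma~\ref{lem:S}~(3) with $a=(q-1)/\nu$. By Lemma~\ref{lem:trace}~(3) and Lemma~\ref{lem:S}~(1),
\begin{align*}
&H^0\big(E,qQ_i-(q-1)(K_E+\Lambda_i)\big)\\
&\qquad=H^0(E,Q_{i-1})^{q-1}\,H^0\big(E,(q-1)(S_i-\Lambda_i)\big)\,H^0(E,Q_i)\\
&\qquad\subset\cS\big(K_X+q(D_{l,i-1}+\phi^*S_i),\ (q-1)(\lambda+\gamma_i)+\lambda'\big).
\end{align*}
By Lemma~\ref{lem:trace}~(1), $\Phi^e$ maps the first space onto $H^0(E,Q_i)$. Hence Lemma~\ref{lem:S}~(4) gives
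$$\lambda_{l,i}\ge\frac{(q-1)(\lambda+\gamma_i)+\lambda'}{q}-\eta.$$
Letting $q\to\infty$, and then $\eta\to0$ and $\lambda\to\lambda_{l,i-1}$, we obtain \eqref{eq:increase}.

Now \eqref{eq:lambda} and \eqref{eq:increase} give, for all $l$,
$$\frac l{3c}\le\lambda_{l,0}\le\deg\phi^*Q_0+lr\deg(\phi^*N+K_{X/E}).$$
This contradicts \eqref{eq:small} for large $l$.
\end{proof}

\section{Fibers over klt singularities}\label{sec:main}

From now on, $k$ is any algebraically closed field of characteristic $p>0$. The following well-known lemma lets us pass from one resolution to other birational models.

\begin{lem}\label{lem:smooth}
Let $h:Y'\to Y$ be a proper birational morphism of varieties with $Y$ smooth. Then the fibers of $h$ over closed points are rationally chain connected, and each proper rational curve in $Y$ is the image of a rational curve in $Y'$.
\end{lem}

\begin{proof}
Let $y_1,y_2$ be closed points over $y\in Y$. Choose arcs $\alpha_i:\Spec k[[t]]\to Y'$ centered at $y_i$ whose generic points lie in the locus where $h$ is an isomorphism. In formal coordinates at $y$, the formula $h\alpha_1(t_1)+h\alpha_2(t_2)$ defines a morphism $\Spec k[[t_1,t_2]]\to Y$. It lifts to a rational map to $Y'$, which we resolve by blowing up closed points. The image of the closed fiber connects $y_1$ and $y_2$.

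The local ring of $Y$ at the generic point of a curve is regular. So it is dominated by a valuation ring of $k(Y)$ with the same residue field. The center of this valuation on $Y'$ maps birationally onto the curve.
\end{proof}

\begin{thm}\label{thm:main}
Let $(X,\Delta)$ be a pair, let $f:X\to S$ be a non-constant projective morphism to a variety, and let $s\in S$ be a closed point. Suppose that
\begin{itemize}
\item $-(K_X+\Delta)$ is $f$-ample, and
\item $(X,\Delta,\mathfrak m_s\cO_X)$ has a log resolution.
\end{itemize}
Let $g:Y\to X$ be a proper birational morphism. Then each connected component of $(f\circ g)^{-1}(s)$ is rationally chain connected modulo the inverse image of the non-klt locus of $(X,\Delta)$.
\end{thm}

\begin{proof}
We may assume that $S$ is affine and that $\dim X\ge2$. The non-klt locus can be read off from the log resolution, and chains of rational curves specialize. So we may also assume that $k$ is uncountable.

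Let $W$ be the set of points of the fiber that lie over the non-klt locus. Call a closed subset of the fiber \emph{good} if either all its points are chain connected to each other in the fiber, or all its points are chain connected to $W$ in the fiber. The union of two good subsets that meet is good. It is therefore enough to cover the fiber by finitely many good subsets.

Suppose first that $g$ is the log resolution, with $F$ and $G$ as in Definition~\ref{defn:res}. The fiber is $\Supp F$, and $\cO_Y(-F)$ is globally generated. Write $K_Y+\Delta_Y=g^*(K_X+\Delta)$. Let $\Gamma_0$ be obtained from $\Delta_Y$ by adding a small positive rational multiple of $G$, and then much smaller general positive rational multiples of the components of $F$. We can arrange the following:
\begin{itemize}
\item $-(K_Y+\Gamma_0)$ is ample;
\item the components of $\Gamma_0$ with coefficient at least one lie over the non-klt locus;
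\item if $E_1,\dots,E_m$ are the components of $F$ with coefficient less than one in $\Gamma_0$, and $E_i$ has coefficient one in $\Gamma_0+t_iF$, then $0<t_1<\dots<t_m$.
\end{itemize}
The other components of $F$ lie in $W$, so they are good. We show by induction on $i$ that $E_i$ is good.

Put $\Gamma:=\Gamma_0+t_iF$. Then $-(K_Y+\Gamma)$ is ample. Since $\Gamma\ge\Delta_Y$ and $\Delta\ge0$, the components of $\Gamma$ with negative coefficients are $g$-exceptional. By Theorem~\ref{thm:extension}, we can apply Theorem~\ref{thm:criterion} to $E_i$ and $\Theta:=(\Gamma-E_i)|_{E_i}$. If $E_i$ is rationally chain connected, then it is good. Otherwise all its points are chain connected to one component $B_0$ of $\Theta$ with coefficient at least one. This component lies in $W$ or in some $E_j$ with $j<i$. So $B_0$ is good, and hence $E_i$ is good.

For an arbitrary $g$, take a variety $Y'$ with proper birational morphisms over $X$ to both $Y$ and the log resolution. By Lemma~\ref{lem:smooth}, the inverse image in $Y'$ of each component of $F$ is good. Its image in $Y$ is then good, and these images cover the fiber.
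\end{proof}

\begin{cor}\label{cor:main}
The assertions of Corollary~\ref{cor:intro} hold.
\end{cor}

\begin{proof}
Assertion (1) is Theorem~\ref{thm:main} for $f=\mathrm{id}_X$.

For (2), apply (1) to the closure of the graph of the rational map. Its fiber over $x$ embeds in the target, so it is a single point. As $X$ is normal, Zariski's main theorem shows that the projection from the graph is an isomorphism near $x$.

Finally, suppose that the hypothesis holds at all closed points, and let $g:Y\to X$ be proper and birational. By (1), sending a closed point of $X$ to the class of any point above it defines a surjection $\theta:Z_0(X)\to\mathrm{CH}_0(Y)$. It satisfies $\theta(g_*\zeta)=[\zeta]$ for every zero-cycle $\zeta$ on $Y$. Let $u$ be a non-zero rational function on a curve $C\subset X$. Choose a curve $C'\subset Y$ mapping onto $C$, say with degree $d$. Then
$$d\,\theta(\operatorname{div}_Cu)=\theta(g_*\operatorname{div}_{C'}u)=0.$$
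Hence $\theta$ induces an inverse of $g_*:\mathrm{CH}_0(Y)_{\bQ}\to\mathrm{CH}_0(X)_{\bQ}$.
\end{proof}

\end{document}
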